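# The Erdős–Rényi critical window on all vertex-transitive expanders

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that critical bond percolation on every sequence of vertex-transitive expanders has the Erdős–Rényi scaling limit. The window has relative width $n^{-1/3}$, and the cluster sizes divided by $n^{2/3}$ converge to Aldous's multiplicative coalescent. There is no assumption on degree, girth or the size of the spectral gap. In bounded degree we use OpenAI's recent $\ell^2$ theorem for infinite nonamenable graphs. We also prove a universality criterion for arbitrary matrices of edge rates, stated in terms of the Perron vector. It gives Aldous's limit for every irreducible critical $L^2$ kernel with an $L^3$ Perron eigenfunction.

## 1. Results

Let $\xi(\lambda)$, $\lambda\in\mathbb R$, be the standard multiplicative coalescent [2]. At time $\lambda$ it is distributed as the ranked lengths of the excursions of $B_s+\lambda s-s^2/2$ above its past minimum, where $B$ is Brownian motion. We write $X_n\Rightarrow\xi$ if $(X_n(\lambda_n^j))_{j\le k}\to(\xi(\lambda^j))_{j\le k}$ in law in $(\ell^2)^k$ whenever $\lambda^j_n\to\lambda^j$. Percolation at different parameters is always coupled monotonically.

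**Theorem 1.** Let $G_n$ be vertex-transitive simple graphs with $n\to\infty$ vertices and arbitrary degrees $d=d_n$. Suppose their simple random walk matrices $K$ satisfy $\lambda_2(K)\le1-\gamma$ for a fixed $\gamma\in(0,1)$. Let $\mathcal C_i(p)$ be the $i$-th largest cluster of $p$-bond percolation. There are deterministic $p_n$, and deterministic $a_n,b_n$ bounded away from $0$ and $\infty$, such that
$$a_nn^{-2/3}\Big(\big|\mathcal C_i\big(p_n(1+b_n\lambda n^{-1/3})\big)\big|\Big)_{i\ge1}\Rightarrow\xi(\lambda).$$
If $d\to\infty$, then $dp_n\to1$. If $G_n$ converges locally to $G$, then $p_n\to p_c(G)$.

In particular, by monotonicity, $n^{-2/3}|\mathcal C_1(p)|$ tends to $0$ below this window and to $\infty$ above it.

In bounded degree the proof uses the following theorem, from a September 2026 preprint.

**(O)** [22, Theorem 1.1]. *On every infinite, connected, locally finite, nonamenable transitive graph, the matrix $\mathbb P_{p_c}(x\leftrightarrow y)$ is a bounded operator on $\ell^2$.*

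We apply (O) only to local limits of $G_n$. It is not needed if $d\to\infty$. It is elementary if the girth tends to infinity, and for hyperbolic limits it is due to Hutchcroft [16].

Our second theorem needs no symmetry and no limiting object. A *rate matrix* $\rho$ is a finite symmetric nonnegative matrix with zero diagonal. The graph $\mathcal G(\rho)$ contains each edge $xy$ independently with probability $1-e^{-\rho_{xy}}$. We write $f(A)=\sum_{x\in A}f_x$, and $\|\cdot\|_F$ for the Frobenius norm.

**Theorem 2.** Fix $\gamma\in(0,1)$. Let $M=M_n$ be rate matrices with $\lambda_1(M)=1$, $\lambda_2(M)\le1-\gamma$, and Perron vector $v\ge0$, $\|v\|_2=1$. Put $\sigma=\|v\|_3$ and assume
$$\delta:=\|v\|_\infty\|M\|_F/\sigma\longrightarrow0 .$$
Let $f\ge0$ satisfy $\langle f,v\rangle\ge\gamma\|f\|_2>0$. Let $X_n(\lambda)$ list the numbers $\sigma f(A)/\langle f,v\rangle$ in decreasing order, over the clusters $A$ of $\mathcal G((1+\lambda\sigma^2)M)$. Then $X_n\Rightarrow\xi$.

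**Corollary 3.** Let $\kappa\ge0$ be a symmetric kernel in $L^2(\mu\otimes\mu)$, where $\mu$ is a probability measure. Suppose its operator has norm $1$ and that the eigenvalue $1$ is simple, with eigenfunction $u\in L^3(\mu)$, $\int u\,d\mu=1$. Put $\alpha=\int u^2d\mu$ and $\beta=\int u^3d\mu$. Sample $x_1,\dots,x_n$ independently from $\mu$, and use the rates $(1+\lambda n^{-1/3})\kappa(x_i,x_j)/n$. Then
$$\beta^{1/3}n^{-2/3}(|\mathcal C_i|)_{i\ge1}\Rightarrow\xi(\alpha\beta^{-2/3}\lambda).$$

### Previous results

*Kernels.* Aldous's limit is classical in rank one [2, 8]. Baslingker, Bhamidi, Broutin, Sen and Wang [5] treat $L^3$ graphons under further regularity conditions. Our starting point is the paper of Hu and Sun [15]. They obtain the scaling of Corollary 3, as a local point-process limit, for continuous kernels on compact spaces under a projective regularity condition. Corollary 3 gives $\ell^2$ convergence without regularity assumptions, and its condition $u\in L^3$ says only that $\beta$ is finite.

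*Deterministic graphs.* On expanders, uniqueness and the threshold of the giant cluster were studied in [4, 6]. The best results in the critical window were the following.

- Borgs, Chayes, van der Hofstad, Slade and Spencer [11] proved that $|\mathcal C_1|$ has order $n^{2/3}$, assuming that the finite triangle diagram is small.
- Nachmias [20] proved this order for transitive expanders of girth at least $(\frac23+\epsilon)\log_{d-1}n$.
- Blanc-Renaudie, Broutin and Nachmias [9] proved the scaling limit for transitive graphs with $d\to\infty$ under non-backtracking walk conditions. These cover the hypercube and high-degree expanders of logarithmic girth.
- Blanc-Renaudie and Nachmias [10] proved it for high-dimensional tori.

Random regular graphs are treated in [21], and orders of magnitude for free-field level sets on expanders in [14].

To our knowledge, the scaling limit was not known for any bounded-degree family of transitive expanders, and for general transitive expanders even the exponents $2/3$ and $1/3$ were open. We treat cluster sizes only. We do not obtain the surplus or metric limits proved in [5, 9, 15] in their settings.

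### Method

Theorem (O) does not transfer directly to $G_n$, because local convergence does not control the second eigenvalue of the two-point matrix. Lemma 7 closes this gap. It shows that a long connection can be cut and rejoined by an $R$-step random walk, at a cost independent of $R$. We then contract the barely subcritical clusters and apply Theorem 2 to the resulting inhomogeneous random graph. Its hypotheses can be checked with estimates that lose constant factors, so no lace expansion or incipient infinite cluster is needed.

Starting the coalescent from barely subcritical clusters follows [7, 9, 10]. The spectrum of their contact matrix, and the size cutoff $n^{3/5}$, appear in [10]. Lemma 7 combines ideas from Kesten's pattern theorem and the Burton–Keane trifurcation argument. Random walk corridors are used for a different purpose in [22].

## 2. Tools

Let $\tau=\tau_\rho$ be the matrix $\mathbb P(x\leftrightarrow y)$ and let $C_x$ be the cluster of $x$. Sums $\sum_A$ run over clusters, and $\sum_{A\ne B}$ over ordered pairs of clusters. Put $D(A,B)=\langle1_A,D1_B\rangle$. Matrix inequalities and powers of vectors are entrywise. An unmarked norm is the $\ell^2$ norm or its operator norm. We write $X\asymp_PY$ if $X/Y$ and $Y/X$ are tight.

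The BK inequality gives, for rate matrices $\rho$ and $D$,
$$\tau_{\rho+D}\le\tau_\rho+\tau_\rho D\tau_{\rho+D},\qquad\tau_{\rho+D}\le\sum_{k\ge0}(\tau_\rho D)^k\tau_\rho. \tag{1}$$
For rates $tM$, Russo's formula gives the derivative in $t$:
$$\dot\tau(x,y)=\mathbb E[M(C_x,C_y);C_x\ne C_y]\le(\tau M\tau)(x,y). \tag{2}$$
The tree-graph inequalities [1] give, for $f\ge0$,
$$\mathbb P(x\leftrightarrow y\leftrightarrow z)\le\sum_w\tau_{xw}\tau_{yw}\tau_{zw},\qquad\mathbb E\sum_Af(A)^4\le3\|\tau\|\,\|\tau f\|_4^4. \tag{3}$$

Given that $A$ is a cluster, the remaining graph is percolation on the complement of $A$, so other clusters are stochastically smaller. We call this *conditioning*. For symmetric $D\ge0$, $f\ge0$ and increasing $\psi\ge0$, it gives
$$\mathbb E\sum_{A\ne B}D(A,B)^2\le\operatorname{Tr}(\tau D\tau D)\le\|\tau\|^2\|D\|_F^2, \tag{4}$$
$$\operatorname{Var}\sum_Af(A)\psi(f(A))\le\mathbb E\sum_Af(A)^2\psi(f(A))^2. \tag{5}$$

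We use four facts about the coalescent.

**(A1)** [2, Proposition 4]. Let weights $x_i$ have power sums $S_k=\sum x_i^k$. If $S_3/S_2^3\to1$, $q-1/S_2\to\lambda$ and $\max x_i/S_2\to0$, then the ranked cluster weights for the rates $qx_ix_j$ converge to $\xi(\lambda)$ in $\ell^2$.

**(A2)** [2, Proposition 5]. The multiplicative coalescent has the Feller property in $\ell^2$.

**(A3)** [2, Lemma 17]. If the ranked sequence $X'$ comes from $X$ by merging parts and increasing weights, then $\|X'-X\|^2\le\|X'\|^2-\|X\|^2$.

**(A4)** [3]. As $\lambda\to-\infty$, $\|\xi(\lambda)\|^{-2}+\lambda\to0$ and $|\lambda|^3\|\xi(\lambda)\|_3^3\to1$ in probability. As $\lambda\to+\infty$, the largest part tends to infinity in probability.

**Lemma 4.** Let $x\ge0$ and $S_k=\sum_Ax(A)^k$. If $\mathbb ES_4\lesssim\eta^5$ with $\eta\le1$, then
$$\mathbb E|S_2-\mathbb ES_2|\lesssim\eta^{5/2},\qquad\mathbb E|S_3-\mathbb ES_3|\lesssim\eta^{7/2}.$$

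*Proof.* By (5), $\operatorname{Var}S_2\le\mathbb ES_4$. Likewise $\sum_Ax(A)\min(x(A),\eta)^2$ has variance at most $\eta^2\mathbb ES_4$. It differs from $S_3$ by at most $S_4/\eta$. ∎

**Lemma 5.** (a) Suppose $\theta:=\|\tau_\rho\|\,\|\rho-\rho'\|_F\le1/2$. Then $\|\tau_{\rho'}\|\le2\|\tau_\rho\|$. For weights $x\ge0$, the ranked cluster weights $X,X'$ of the two graphs satisfy $\mathbb E\|X-X'\|^2\le8\theta\|\tau_\rho\|\|x\|^2$.

(b) If finitely supported ranked sequences $y=y^{(n)}$ converge in $\ell^2$, and $\rho_{ij}=by_iy_j$ for $i\ne j$ with $b$ fixed, then $\|\tau_\rho\|$ is bounded.

*Proof.* (a) Let $\rho^-=\min(\rho,\rho')$ and $\rho^+=\max(\rho,\rho')$. By (1), $\|\tau_{\rho^+}-\tau_{\rho^-}\|\le2\theta\|\tau_\rho\|$. This gives the first claim. For the second, compare both graphs with $\mathcal G(\rho^-)$, using (A3) and $\mathbb E\sum_Ax(A)^2=\langle x,\tau x\rangle$.

(b) Choose $I=\{1,\dots,k\}$ with $b\sum_{i>k}y_i^2\le1/2$ for all $n$. Let $\tau_0$ be the two-point matrix off $I$, so that $\|\tau_0\|\le2$. Put $\phi_i=\mathbb P(i\leftrightarrow I)$. By BK, $\phi\le1_I+\tau_0\rho1_I$ and $\tau_\rho\le\tau_0+\phi\phi^T$. ∎

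## 3. Proof of Theorem 2

Put $F=\|M\|_F\ge1$ and $\omega=\sigma^2$. Since $\sigma^3\le\|v\|_\infty=\delta\sigma/F$, we have
$$F\omega\le\delta,\qquad\|v\|_4^4\le\delta\omega^2.$$
Let $\varepsilon_0=\omega\delta^{-1/10}\to0$. For $\varepsilon\in[\varepsilon_0,2\varepsilon_0]$ put $t=1-\varepsilon$ and $\eta=\omega/\varepsilon\asymp\delta^{1/10}$. Then $F\lesssim\eta^9/\varepsilon$. Normalize $\langle f,v\rangle=1$.

**Step 1: the two-point matrix.** Let $\tau=\tau_{tM}$ and $H=(I-tM)^{-1}$. We claim that
$$0\le H-\tau\le H\Theta H,\qquad\Theta_{ab}=\big((H-I)_{ab}\big)^2+1_{a=b}(H_{aa}-1).$$
Realize the graph as a multigraph with Poisson$(tM_{ab})$ edges between $a$ and $b$. The entry $H_{xy}$ sums the weights of all walks from $x$ to $y$. Walks with a repeated vertex contribute at most $\sum_aH_{xa}(H_{aa}-1)H_{ay}$. The others give the expected number of open simple paths.

If there are two or more such paths, then each has an edge-disjoint open bypass between two of its vertices $a\neq b$. The expected number of paths with a bypass is at most $\sum_{a\ne b}H_{xa}((H-I)_{ab})^2H_{by}$. This proves the claim.

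By the spectral gap, $H-I=(t/\varepsilon)vv^T+Q$ with $\|Q\|_F\le F/\gamma$. Also
$$H_{aa}-1=t^2(MHM)_{aa}\le v_a^2/\varepsilon+(M^2)_{aa}/\gamma.$$
Hence $\langle v,\Theta v\rangle\lesssim\sigma^6/\varepsilon^2+\|v\|_4^4/\varepsilon+\|v\|_\infty^2F^2\lesssim\eta^2\omega$. As $Hv=v/\varepsilon$, the function $h(t)=\langle v,\tau v\rangle$ satisfies
$$0\le1/\varepsilon-h(t)\lesssim\eta^3/\varepsilon. \tag{6}$$

**Step 2: merging rates.** Apply (6) at $\varepsilon_0$ and at $2\varepsilon_0$. Since $\int_{\varepsilon_0}^{2\varepsilon_0}\varepsilon^{-2}d\varepsilon=1/(2\varepsilon_0)$, some $\varepsilon$ in this interval has $\dot h(t)\ge(1-C\eta^3)\varepsilon^{-2}$. Fix it.

By (2), $\dot h=\mathbb E\sum_{A\ne B}M(A,B)v(A)v(B)$. So (4) and conditioning give
$$\mathbb E\sum_{A\ne B}\big(M(A,B)-v(A)v(B)\big)^2\le\operatorname{Tr}(HMHM)-2\dot h+\varepsilon^{-2}\lesssim F^2+\eta^3\varepsilon^{-2}.$$
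Put $x_A=\sigma v(A)$. Let $D_{AB}=\omega M(A,B)-x_Ax_B$ for $A\ne B$, and $D_{AA}=0$. Then
$$\|D\|_F=O_P(\eta^{5/2}). \tag{7}$$

**Step 3: power sums.** Couple $Z_i=v(C_i)\le T_i$, where $T_i$ is the total $v$-weight of the Poisson branching process with mean matrix $tM$ started at $i$. Let $m_k=(\mathbb ET_i^k)_i$. For $k\ge2$, the $k$-th cumulant of $T_i$ is $(tMm_k)_i$. Thus
$$m_1=v/\varepsilon,\qquad m_2=H(m_1^2),\qquad m_3\le3H(m_1m_2).$$
It follows that $\sigma^3\langle v,m_2\rangle=\eta^3$ and
$$\sigma^4\langle v,m_3\rangle\le3\sigma^4\varepsilon^{-4}\big(\sigma^6/\varepsilon+\|v\|_4^4/\gamma\big)\lesssim\eta^5 .$$

The sums $S_k=\sum_Ax_A^k$ have means $\sigma^k\sum_iv_i\mathbb EZ_i^{k-1}$. So $\mathbb ES_4\lesssim\eta^5$, and $\mathbb ES_2=\eta-O(\eta^4)$ by (6). Since $T^2-Z^2\le2(T-Z)^{1/2}T^{3/2}$, Cauchy–Schwarz gives $\mathbb ES_3=\eta^3-O(\eta^{9/2})$. Lemma 4 now yields
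$$1/S_2-1/\eta\to0,\qquad S_3/S_2^3\to1,\qquad\max_Ax_A/S_2\le S_4^{1/4}/S_2\to0 \tag{8}$$
in probability.

**Step 4: the weight $f$.** Write $\tau-vv^T/\varepsilon=N_+-N_-$, using entrywise positive and negative parts. Then $N_+\le I+|Q|$, so $\|N_+\|\lesssim F$. Also $N_-\le vv^T/\varepsilon$, so by (6)
$$\|N_-\|_F^2\le\langle v,N_-v\rangle/\varepsilon\lesssim\eta^3/\varepsilon^2.$$
The vector $g=f-v$ has bounded norm and is orthogonal to $v$. Therefore
$$\mathbb E\sum_A(\sigma g(A))^2=\omega\langle g,\tau g\rangle\lesssim\eta^{5/2}. \tag{9}$$

**Step 5: entering the window.** Fix $\lambda_0<0$ below all the times considered, and put $q=1/\eta+\lambda_0$. Condition on the graph at time $t$. Between $t$ and $1+\lambda_0\omega$, its clusters are joined with rates $\rho'=\rho+qD$, where $\rho_{AB}=qx_Ax_B$.

By (8) and (A1), the cluster weights for $\rho$ converge to $\xi(\lambda_0)$. Moreover $\|\tau_\rho\|\le(1-qS_2)^{-1}=O_P(1/\eta)$. By (7), Lemma 5(a) applies with $\theta=O_P(\eta^{1/2})$ and $\|\tau_\rho\|\|x\|^2=O_P(1)$. So the ranked weights $y_a=\sigma v(a)$ of the actual clusters $a$ at time $1+\lambda_0\omega$ converge to $\xi(\lambda_0)$.

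We also have $\|\tau_{\rho'}\|=O_P(1/\eta)$. Applying (4) to $|D|$, and using (7) and (9), we get
$$\sum_{a\ne b}(\omega M(a,b)-y_ay_b)^2=O_P(\eta^3),\qquad\sum_a(\sigma g(a))^2=O_P(\eta^{3/2}).$$

By Skorokhod representation, assume that $y$ converges and that these two sums tend to zero almost surely. Condition on the graph at time $1+\lambda_0\omega$. For $\lambda_n\to\lambda$, the rates up to time $1+\lambda_n\omega$ differ from $(\lambda-\lambda_0)y_ay_b$ by $o(1)$ in Frobenius norm. Lemma 5 and (A2) give joint convergence of the $\sigma v$-weights to $\xi$.

The two-point matrices in this last step have bounded norm, so the $\sigma g$-weights still tend to zero in $\ell^2$. Since $f=v+g$ and ranking contracts $\ell^2$ distances, the theorem follows. ∎

## 4. Proof of Corollary 3

Let $\phi=u/\sqrt\alpha$. As $\phi\in L^3$, there is $k_n=o(n^{1/3})$ such that $\psi=\phi1_{\phi\le k_n}$ satisfies $\|\phi-\psi\|_2^2=o(n^{-1/3})$. Put $z_i=\psi(x_i)/\sqrt n$, and $M_{ij}=\kappa(x_i,x_j)/n$ for $i\ne j$.

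We have $\|M\|_F=O_P(1)$. For $L^2$ kernels, the spectrum of $M$ converges in $\ell^2$ to that of the operator [19, Theorem 3.1]. So $\lambda_2(M)$ stays away from $1$. Conditioning on $x_i$ in the $i$-th coordinate gives
$$\mathbb E\|Mz-z\|^2\le k_n^2\|\kappa\|_2^2/n+(2\|\phi-\psi\|_2+1/n)^2=o(n^{-1/3}).$$
Since $\int\psi^4\lesssim k_n$, we also have $\|z\|^2=1+o_P(n^{-1/3})$ and $\|z\|_4^4=o_P(n^{-2/3})$.

Write $\kappa=\phi\otimes\phi+\kappa_0$, so that the operator of $\kappa_0$ annihilates $\phi$. Then
$$\langle z,Mz\rangle=\|z\|^4-\|z\|_4^4+n^{-2}\sum_{i\ne j}\kappa_0(x_i,x_j)\psi(x_i)\psi(x_j).$$
The last term has mean $O(\|\phi-\psi\|_2^2)$. Its variance is $O(k_n^2\|\phi-\psi\|_2^2/n+k_n^4/n^2)=o(n^{-2/3})$. So the Rayleigh quotient of $z$ is $1+o_P(n^{-1/3})$.

By the gap, the part of $z$ orthogonal to $v$ has norm $O(\|Mz-z\|)$. Hence $\|v-z\|=o_P(n^{-1/6})$ and $\lambda_1(M)=1+o_P(n^{-1/3})$. With the law of large numbers, this gives
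$$\|v\|_\infty=o_P(n^{-1/6}),\qquad\|v\|_3\sim\beta^{1/3}\alpha^{-1/2}n^{-1/6},\qquad\langle1,v\rangle\sim\sqrt{n/\alpha}$$
in probability. Apply Theorem 2 to $M/\lambda_1(M)$ with $f=1$, conditionally on the types. ∎

## 5. Mean-field bounds on transitive expanders

We now use rates $tK$ on $G_n$, so that $p=1-e^{-t/d}$. Fix a vertex $o$ and let $\chi(t)=\mathbb E|C_o|$. Define $t_*$ by $\chi(t_*)=n^{1/3}/2$. Since $\chi(t)\le1/(1-t)$ for $t<1$, we have $t_*\ge1-o(1)$.

Let $L=(I+K)/2$, and let $\Pi$ be the matrix with all entries $1/n$. By the spectral gap and Riesz–Thorin interpolation,
$$\varepsilon_R:=\sup_n\ \sup_{1.01\le r\le3}\|L^R-\Pi\|_{r\to r}\longrightarrow0\qquad(R\to\infty).$$

The first lemma is a form of the Aizenman–Newman argument [1] that is uniform in the degree.

**Lemma 6.** For $t\ge1/2$, the quantity $J_R=\mathbb E\sum_{A\ne B}|A||B|L^R(A,B)$ satisfies
$$n\chi^2\big(1-(L^R\tau^3)_{oo}\big)\le J_R\le3^Rn\dot\chi .$$

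*Proof.* Condition on $C_u$. Deleting it lowers $\tau_{vy}$ by at most $\sum_{z\in C_u}\tau_{vz}\tau_{zy}$. With (3), this gives $\mathbb E[|C_u||C_v|;C_u\ne C_v]\ge\chi^2(1-(\tau^3)_{uv})$. Summing against $L^R_{uv}$ proves the lower bound.

Define $I_j$ like $J_R$, with $K^j$ in place of $L^R$. Then $I_0=0$ and $I_1=n\dot\chi$. Expand $I_{j+1}$ as a sum over $x,u\in A$, over $v,y\in B$, and over $u'$, with weight $K_{uu'}K^j_{u'v}$. The terms with $u'\in A$ contribute at most $I_j$. Those with $u'\in B$ contribute at most $I_1$.

In the remaining terms, open the edge $uu'$. This multiplies the probability by $e^{t/d}-1\ge tK_{uu'}$. The vertex $u$ can be recovered, since $uu'$ is then the last edge of every open simple path from $x$ to $u'$. So these terms contribute at most $I_j/t$.

Thus $I_{j+1}\le3I_j+I_1$, and $I_j\le3^jI_1$. Finally, $L^R$ is an average of the $K^j$ with $j\le R$. ∎

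### 5.1 Replacing a pivotal edge by a random walk

**Lemma 7.** Fix $d$, $D<\infty$ and $p_0>0$. For every $\zeta\in(0,1)$ there are $\alpha>0$ and $C_\zeta<\infty$, and then for every $R\ge1$ a number $\chi_R$, with the following property. Suppose a finite transitive graph of degree $d$ satisfies
$$p\in[p_0,1-p_0],\qquad(\tau^4)_{oo}\le D,\qquad(L^R\tau^4)_{oo}\le\alpha,\qquad\chi\ge\chi_R.$$
Then $\dot\tau\le C_\zeta\,\tau L^R\tau+Z$, where $Z\ge0$ is symmetric with row sums at most $\zeta\chi^2$.

The point is that $C_\zeta$ does not depend on $R$.

*Proof.* Implicit constants depend only on $d,D,p_0$. Constants $C_R$ may also depend on $R$.

Give a lazy walk $\pi=(\pi_0,\dots,\pi_R)$ the weight $\ell(\pi)$, with a factor $1/2$ for each hold and $1/(2d)$ for each move. For a connected subgraph $H$ and $x,y\in H$, define
$$N(H,x,y)=\sum_{\pi\text{ in }H}\ell(\pi)\sum_{S\subseteq E(\pi)}\Big(\frac{1-p}p\Big)^{|S|}\,1\{x\leftrightarrow\pi_0,\ \pi_R\leftrightarrow y,\ x\nleftrightarrow y\text{ in }H-S\}.$$
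This is symmetric in $x$ and $y$. If $x\leftrightarrow y$, let $N_{xy}=N(C_x,x,y)$, and let $P_{xy}$ be the number of open pivotal edges for this connection. Otherwise set both to zero.

Opening the closed edges $S$ of $\pi$ gives, for every function $\Phi\ge0$ of the configuration $\omega$,
$$\mathbb E[N_{xy}\Phi]=\sum_\pi\ell(\pi)\,\mathbb E[\Phi(\omega\cup\pi);\ x\leftrightarrow\pi_0,\ \pi_R\leftrightarrow y,\ x\nleftrightarrow y]. \tag{10}$$
Here the sum is over all lazy walks in the underlying graph. In the same way,
$$\tfrac{1-p}{pd}\,\mathbb E[P_{xy}\Phi]=\sum_{u,v}K_{uv}\,\mathbb E[\Phi(\omega\cup uv);\ x\leftrightarrow u,\ v\leftrightarrow y,\ x\nleftrightarrow y]. \tag{11}$$
In particular, $\mathbb EN_{xy}\le(\tau L^R\tau)_{xy}$ and $\dot\tau_{xy}\lesssim\mathbb EP_{xy}$.

*Step 1: $N$ is almost additive.* Let $A\ni x,u$ and $B\ni v,y$ be distinct clusters. If $uv$ is an edge, each term on the right below also occurs on the left, so
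$$N(A\cup B\cup uv,x,y)\ge N(A,x,u)+N(B,v,y). \tag{12}$$
Now let $\pi$ be a lazy walk from $u$ to $v$, and let $H$ be the cluster of $x$ after opening $\pi$. We claim that
$$N(H,x,y)\le N(A,x,u)+N(B,v,y)+C_R. \tag{13}$$

Consider a nonzero term $(\pi',S')$ on the left. The walks $\pi'$ that meet $\pi$ contribute at most $C_R$. Any other $\pi'$ lies in one original cluster. That cluster is $A$ or $B$, since otherwise $A\cup\pi\cup B$ still joins $x$ to $y$. Say it is $A$.

In $H-S'$ all of $\pi$ is connected to $y$. So in $A-S'$ the component of $x$ contains $\pi'_0$ and avoids $\pi$, while $\pi'_R$ is connected to some vertex $u'$ of $\pi$. If $u'\leftrightarrow u$ in $A-S'$, the term occurs in $N(A,x,u)$. Otherwise $S'$ separates $x,u,u'$ pairwise in $A$.

For fixed $u'$, any two terms $(\pi',S')$ and $(\pi'',S'')$ of this last kind have intersecting walks. Suppose not. Then $\pi''$ lies in one component of $A-S'$, and two of $x,u,u'$ lie in other components. Each of those components meets $\pi'$, because $A$ is connected. These two vertices are therefore connected in $A-S''$, a contradiction.

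There are at most $R+1$ choices of $u'$, and at most $C_R$ walks meet a given walk. So the terms of the last kind contribute at most $C_R$. This proves (13).

*Step 2: $N$ is rarely small.* Let $Y_u=\#\{x\in C_u:N_{xu}\le\alpha\chi\}$ and $\bar Y=\mathbb EY_u$. For vertex-disjoint connected subgraphs $A\ni u$ and $B\ni v$,
$$\mathbb P(C_u=A,\,C_v=B)=\mathbb P(C_u=A)\,\mathbb P(C_v=B)\,(1-p)^{-dK(A,B)}. \tag{14}$$
By (3), $\mathbb E[|C_u|;z\in C_u]\le\chi(\tau^2)_{uz}$. So for independent copies of the two clusters, intersecting pairs contribute at most $\chi^2(\tau^4)_{uv}$ to the mean of $Y_uY_v$. By (14),
$$\sum_{u,v}L^R_{uv}\,\mathbb E[Y_uY_v;C_u\ne C_v]\ge n\bar Y^2-\alpha n\chi^2.$$
By (13) and (10), the left side is at most
$$\sum_{x,y}\mathbb E[N_{xy};N_{xy}\le2\alpha\chi+C_R]\le(2\alpha\chi+C_R)n\chi.$$
Taking $\chi_R=C_R/\alpha$, we obtain $\bar Y^2\le4\alpha\chi^2$.

*Step 3: conclusion.* By (11) and (12),
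$$\sum_{x,y}\mathbb E[P_{xy};N_{xy}\le\alpha\chi]\lesssim\sum_{u,v}K_{uv}\,\mathbb E[Y_uY_v;C_u\ne C_v].$$
By (14), pairs with $dK(C_u,C_v)\le1/\zeta$ contribute at most $(1-p)^{-1/\zeta}n\bar Y^2$. By conditioning, the others contribute at most
$$\zeta d\;\mathbb E\sum_{A\ne B}|A||B|K(A,B)^2\le\zeta d\chi^2\operatorname{Tr}(K\tau^2K\tau^2)\le\zeta dDn\chi^2.$$
With $\alpha=\zeta p_0^{1/\zeta}$, the total is $O(\zeta n\chi^2)$.

Next, BK gives $\sum_{x,y}\mathbb EP_{xy}^2\lesssim n\chi^3$. Hence $\sum_{x,y}\mathbb E[P_{xy};P_{xy}>\chi/\zeta]\lesssim\zeta n\chi^2$. Finally,
$$P_{xy}\le\frac{N_{xy}}{\zeta\alpha}+P_{xy}1\{N_{xy}\le\alpha\chi\}+P_{xy}1\{P_{xy}>\chi/\zeta\}.$$
Take expectations. By transitivity, the last two terms have row sums $O(\zeta\chi^2)$. Rescaling $\zeta$ completes the proof. ∎

### 5.2 A contraction that persists past criticality

Until the last paragraph of the proof of Theorem 1, we work along a subsequence of one of the following two kinds. Constants may depend on the subsequence, and $n$ is large.

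- **Case I.** The degree tends to infinity. Put $t_c=1$.
- **Case II.** The degree is constant and $G_n$ converges locally to $G$. Let $t_c$ correspond to $p_c(G)$.

In Case II, $G$ is infinite and transitive. It inherits the edge expansion of $G_n$, so it is nonamenable and $p_c(G)<1$.

In both cases $\chi(t_c)\to\infty$. In Case I, $|C_o|$ converges in law to the size of a critical Poisson branching process. In Case II, use local convergence and the divergence of $\chi_G(t)$ as $t\uparrow t_c$ [1].

**Proposition 8.** There are $t_1>t_c$ and $C<\infty$ with the following property. For large $n$ there are matrices $U,V\ge0$ and a number $c_0\in[0,C]$ such that
$$\tau_t\le U+V\tau_t,\qquad\|U\|_{r\to r}\le C,\qquad\|V-c_0\Pi\|_{r\to r}\le\tfrac12$$
for all $t\le t_1$ and $r\in[1.01,3]$.

*Proof.* In Case I, choose $R$ with $\varepsilon_R\le1/4$, and put $t_1=2^{1/R}$. By (1), $\tau_t\le I+t_1K\tau_t$, and hence $\tau_t\le I+t_1L\tau_t$. Iterate $R$ times and take $V=2L^R$, $c_0=2$.

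In Case II, fix any $s<t_c$. By sharpness [13], $G$ has a finite set $S\ni o$ with
$$\varphi:=p\sum_{x\in S,\ y\notin S,\ x\sim y}\mathbb P(o\leftrightarrow x\text{ in }S)<1$$
at time $s$. Copying $S$ into $G_n$ and using BK gives $\chi(s)\le|S|/(1-\varphi)$. By (3), the part of a row of $\tau_s$ at distance greater than $k$ has sum at most $\chi^3/k$. Therefore, at each fixed time below $t_c$, the quantities $\chi$ and $(L^R\tau^j)_{oo}$ converge to their values on $G$.

By (O), on $G$ and for $t\le t_c$,
$$(L^R\tau^j)_{oo}\le\|L^R1_o\|\,\|\tau_{t_c}\|^j<\infty.$$
The right side tends to zero as $R\to\infty$. So Lemma 6 gives $\dot\chi\ge c\chi^2$ on $[1/2,s]$ for large $n$, with $c$ independent of $s$. Integrating and passing to the limit yields $\chi_G(t)\le C_G/(t_c-t)$ for $1/2\le t<t_c$.

Apply Lemma 7 with $D=\|\tau_{t_c}^G\|^4+1$ and with $p_0$ suitable for all $t\in[1/2,t_c]$. Make the following choices in order.

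1. Take $\zeta\in(0,1)$ with $C_G^2\zeta\le1/16$.
2. Take $R$ with $C_\zeta\varepsilon_R\le\zeta$, and with $(L^R\tau_{t_c}^4)_{oo}<\alpha$ on $G$.
3. Take $s_0\in(1/2,t_c)$ with $\chi_G(s_0)>\chi_R$.
4. Take $s\in(s_0,t_c)$ with $(t_c-s)\chi_G(s_0)\le1/16$, and put $t_1=2t_c-s$.

By monotonicity, Lemma 7 applies throughout $[s_0,s]$ for large $n$. Set $U=\tau_s$ and
$$V=(t_1-s)\Big(\tau_{s_0}+\int_{s_0}^s(C_\zeta\tau_tL^R\tau_t+Z_t)\,dt\Big)K .$$
Then $V\ge(t_1-s)\tau_sK$, so (1) gives $\tau_t\le U+V\tau_t$ for $t\le t_1$.

Put $c_0=(t_1-s)C_\zeta\int_{s_0}^s\chi^2dt$. Since $\tau\Pi\tau=\chi^2\Pi$,
$$\|V-c_0\Pi\|_{r\to r}\le2(t_c-s)\Big(\chi(s_0)+2\zeta\int_{s_0}^s\chi^2dt\Big)\le\frac18+4\zeta C_G^2+o(1)<\frac12 .\qquad∎$$

### 5.3 Consequences

**Proposition 9.** We have $t_*\to t_c$. For $1/2\le t\le t_*$ the following hold.

(a) $c(t_*-t)\le1/\chi(t)-2n^{-1/3}\le t_*-t$.

(b) $\|\tau^21_o\|_3\le C$ and $(L^R\tau^3)_{oo}\le\chi^3/n+C\varepsilon_R$.

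(c) $\tau_{xy}\le C\chi/n+g_{xy}$, where $g\ge0$ is symmetric with row sums at most $n^{0.01}$.

In addition, for fixed $\lambda\ge0$ and $t\le t_*+\lambda n^{-1/3}$:

(d) $\mathbb P(|C_o|\ge k)\le C_\lambda k^{-1/2}$ for $k\le n^{2/3}$, and $\chi(t)\le C_\lambda n^{1/3}$.

*Proof.* For $f\ge0$ and $t\le t_1$, Proposition 8 gives
$$\tau f\le Uf+(V-c_0\Pi)\tau f+c_0\chi\Pi f.$$
Taking norms and absorbing the middle term gives an inequality of Doeblin–Fortet type:
$$\|\tau f\|_r\lesssim\|f\|_r+\chi\|\Pi f\|_r\qquad(1.01\le r\le3). \tag{15}$$

*Parts (a) and (b).* For $t\le\min(t_1,t_*)$, (15) bounds $\|\tau1_o\|_{3/2}$ and $\|\tau^21_o\|_3$ by constants. By transitivity and cyclicity of the trace, $(L^R\tau^3)_{oo}=\langle\tau1_o,L^R\tau^21_o\rangle$. Hölder's inequality now gives (b) in this range.

As $\chi^3/n\le1/8$, Lemma 6 with a large fixed $R$, together with (2), gives
$$c\chi^2\le\dot\chi\le\chi^2\qquad\text{on }[1/2,\min(t_1,t_*)].$$
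Thus $\min(t_1,t_*)-t_c\le1/(c\chi(t_c))\to0$, and in particular $t_*<t_1$. Since $\chi$ is bounded at each time below $t_c$, we get $t_*\to t_c$. Integration gives (a).

*Part (c).* The proof of (15) also applies to the monotone norm
$$\|f\|_*=\inf\{\|f'\|_{1.01}+\sqrt n\,\|f''\|_2/\chi:\ f=f'+f''\}.$$
Hence $\|\tau1_x\|_*\lesssim1$. So $\tau1_x=f'_x+f''_x$, with nonnegative parts satisfying $\|f'_x\|_1\lesssim n^{1/101}$ and $\|f''_x\|_2\lesssim\chi/\sqrt n$. By (2),
$$\dot\tau_{xy}\le C\chi^2/n+\langle f'_x,K\tau1_y\rangle+\langle\tau1_x,Kf'_y\rangle .$$
Summed over $x$ and $y$, the last two terms are $O(n^{1+1/101}\chi)$. Integrate from $1/2$ to $t$, using $\chi(1/2)\le2$, $\int\chi^2\lesssim\chi(t)$ and $\int\chi\lesssim\log n$. By transitivity, $g=(\tau-C\chi/n)_+$ has row sums $O(n^{1/101}\log n)$ for a suitable $C$.

*Part (d).* We use the entropy method of [12, 18]. We may take $t=t_*+\lambda n^{-1/3}$ and $k\ge16$. Put $t'=t_*-k^{-1/2}$, so that $\chi(t')\lesssim\sqrt k$.

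Exploring $C_o$ tests at most $d|C_o|$ edges. Each test has relative entropy $O((t-t')^2/d)$ between the two parameters. So the relative entropy of the exploration at $t'$ with respect to that at $t$ is $O(\chi(t')(t-t')^2)=O_\lambda(k^{-1/2})$. Relative entropy bounds the squared Hellinger distance. Together with Markov's inequality, this gives
$$\mathbb P_t(|C_o|\ge k)\le2\mathbb P_{t'}(|C_o|\ge k)+O_\lambda(k^{-1/2})=O_\lambda(k^{-1/2}).$$

Let $k_0=\min\{k:\mathbb P(|\mathcal C_1|\ge k)\le1/e\}$. Since $\mathbb P(|\mathcal C_1|\ge k)\le(n/k)\mathbb P(|C_o|\ge k)$, we have $k_0=O_\lambda(n^{2/3})$. Hutchcroft's universal tightness theorem [17, Theorem 2.2] states that
$$\mathbb P(|C_o|\ge k)\le e^{1-k/(9k_0)}\,\mathbb P(|C_o|\ge k_0)\qquad(k\ge k_0).$$
Hence $\chi\lesssim\sum_{k\le k_0}\mathbb P(|C_o|\ge k)=O_\lambda(n^{1/3})$. ∎

## 6. The contact matrix

Put $\eta=1/\log n$, and choose $s$ with $\chi:=\chi(s)=\eta n^{1/3}$. All clusters in this section are at time $s$. Call a cluster *big* if it has at least $m=n^{0.6}$ vertices. For big clusters define
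$$w_A=\frac{|A|}{\sqrt{n\chi}},\qquad W_{AB}=\frac{K(A,B)}\chi1_{A\ne B},\qquad r_A^2=\sum_BW_{AB}^2 .$$
Sums in this section run over big clusters.

By Proposition 9(d),
$$\mathbb E\min(|C_o|,k)\lesssim\sqrt k\qquad(k\le n^{2/3}). \tag{16}$$
By (3), $\mathbb E\sum w_A^4\le3\eta^3$, even if small clusters are included. With (5), (16) and $\sqrt m=o(\chi)$, this gives $\|w\|\to1$ and $\|w\|_\infty\to0$ in probability.

Let $T_{xy}=\mathbb P(x\leftrightarrow y,\ |C_x|\ge m)$.

**Lemma 10.** We have $\|T\|_F\lesssim\chi$, $\sum r_A^2=O_P(1)$ and $\sum r_A^4=O_P(\eta^3)$. For fixed $\beta\in(0,1)$,
$$\mathbb E\sum_{|A|<\beta\chi^2}r_A^2\le C\sqrt\beta+o(1).$$

*Proof.* Mark vertices independently with probability $1/m$. A big cluster contains a mark with probability at least $1-1/e$. By (16), a given vertex is connected to a mark with probability $O(n^{-0.3})$. BK therefore gives $T\lesssim n^{-0.3}\tau^2$.

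With Proposition 9(c), we get $T\le C\chi/n+T_0$, where $T_0=\min(g,Cn^{-0.3}\tau^2)$. By Cauchy–Schwarz and Proposition 9(b),
$$\sum_y(T_0)_{xy}^2\lesssim n^{-0.45}\sum_yg_{xy}^{1/2}\big((\tau^2)_{xy}\big)^{3/2}\lesssim n^{-0.445}.$$
Thus $\|T_0\|_F\lesssim n^{-0.05}\chi$ and $\|T\|_F\lesssim\chi$.

Put $f_A=K1_A$, so that $0\le f_A\le1$ and $\|f_A\|_1=|A|$. Conditioning on $A$ being a cluster gives
$$\mathbb E[r_A^2\mid A]\le\chi^{-2}\langle f_A,Tf_A\rangle\le Cw_A^2+e_A,\qquad e_A:=\chi^{-2}\langle f_A,T_0f_A\rangle .$$
Moreover, $\mathbb E\sum e_A=\chi^{-2}\operatorname{Tr}(TKT_0K)\lesssim n^{-0.05}$. With (16), this proves both statements about $r_A^2$.

By Proposition 9(c), $\|\tau f_A\|_4^4\lesssim\chi^4|A|^4/n^3+n^{0.04}|A|$. Expand $r_A^4$ as a double sum. Use conditioning for the off-diagonal terms and (3) for the diagonal terms. This gives
$$\mathbb E[r_A^4\mid A]\lesssim(w_A^2+e_A)^2+\eta^3w_A^4+n^{0.04}|A|/\chi^3.$$
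Since $\mathbb E\sum|A|\lesssim n^{0.7}$, we get $\mathbb E\sum r_A^41\{e_A\le1\}\lesssim\eta^3$. With high probability, $e_A\le1$ for every big $A$. ∎

**Lemma 11.** For each $\zeta>0$ there is $c>0$ such that, for large $n$ and with probability at least $1-\zeta$,
$$\langle z,Wz'\rangle\ge c\big(\langle z,w\rangle\langle z',w\rangle-\zeta\big)$$
for all $z,z'\ge0$ of norm at most $1$.

*Proof.* Let $W^{(R)}_{AB}=L^R(A,B)/\chi$. Expand the square below, and use conditioning and (16) to restore the small clusters in the cross term:
$$\mathbb E\sum_{A\ne B}(W^{(R)}_{AB}-w_Aw_B)^2\le\frac{\operatorname{Tr}(TL^RTL^R)}{\chi^2}-\frac{2J_R}{n\chi^2}+1+O\Big(\frac{\sqrt m}\chi\Big).$$
The matrix $T$ is symmetric with constant row sums at most $\chi$, so it commutes with $\Pi$. The trace is therefore at most $\chi^2+\varepsilon_R^2\|T\|_F^2$. By Lemma 6 and Proposition 9(b),
$$\mathbb E\sum_{A\ne B}(W^{(R)}_{AB}-w_Aw_B)^2\le C\varepsilon_R+o(1). \tag{17}$$

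We next show that, for fixed $R$ and with high probability, all distinct clusters satisfy
$$L^R(A,B)\le C_R\big(K(A,B)+\log n\big). \tag{18}$$
Fix $x,y$ and $j<R$. Condition on $B=C_y$ with $x\notin B$, and put $f=K^j1_B\le1$. Explore $A=C_x$ off $B$, testing only edges from a discovered vertex to an undiscovered vertex $z$.

Give each test the cost $pf(z)$, and the reward $f(z)$ if the edge is open. The total reward is at most $f(A)=K^j(A,B)$. Every edge from $A$ to $(A\cup B)^c$ is tested, so the total cost is at least
$$pd\,\big(K^{j+1}(A,B)-K^j(A,B)-K(A,B)\big).$$
Since $1-e^{-a}\ge a/2$ on $[0,1]$, the process $\exp(\text{cost}/2-\text{reward})$ is a supermartingale. So the cost is at most $2K^j(A,B)+6\log n$, except with probability $n^{-3}$. As $pd$ is bounded below, a union bound and induction on $j$ prove (18).

The expected number of big clusters is $O(n^{0.1})$. So the error matrix with entries $(\log n)/\chi$ has norm $o_P(1)$. Take $R$ large, and combine (17), Markov's inequality, (18) and $\|w\|_\infty\to0$. ∎

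**Proposition 12.** Let $\lambda_1\ge\lambda_2$ be the top eigenvalues of $W$, and let $v\ge0$ be a unit top eigenvector. Then $\|W\|_F=O_P(1)$ and $\|v\|_\infty=O_P(\eta^{3/4})$. Moreover,
$$\lambda_1\asymp_P1,\qquad\lambda_1-\lambda_2\asymp_P1,\qquad\langle v,w\rangle\asymp_P1,\qquad\|v\|_3\asymp_P\eta^{1/2}.$$

*Proof.* Lemma 10 bounds $\|W\|_F$. Lemma 11 with $z=z'=w/\|w\|$ bounds $\lambda_1$ from below.

Let $z$ be a unit vector with $|z_A|\le2r_A/\lambda_1$ for all $A$. We claim that
$$\langle|z|,w\rangle\asymp_P1,\qquad\|z\|_3\asymp_P\eta^{1/2},\qquad\|z\|_\infty=O_P(\eta^{3/4}). \tag{19}$$
The upper bounds follow from $\|w\|\to1$, $\|z\|_4^4=O_P(\eta^3)$ and $\|z\|_3^3\le\|z\|_4^2$.

For the lower bounds, let $\mathcal B=\{A:|A|\ge\beta\chi^2\}$. By Lemma 10, $\sum_{\mathcal B}z_A^2\ge1/2$ with probability close to $1$ when $\beta$ is small. On $\mathcal B$ we have $w_A\ge\beta\eta^{3/2}$, so $|\mathcal B|=O_P(\eta^{-3})$. Hölder's inequality gives
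$$\tfrac12\le\Big(\sum_{\mathcal B}|z_A|\Big)^{2/3}\|z\|_4^{4/3},\qquad\tfrac12\le|\mathcal B|^{1/3}\|z\|_3^2 .$$
These inequalities prove (19). It applies to $v$, since $v=Wv/\lambda_1$.

It remains to bound the gap when $\lambda_2\ge\lambda_1/2$. Choose a unit vector $z\perp w$ in the span of the top two eigenvectors. Then $z=W\tilde z$ with $\|\tilde z\|\le2/\lambda_1$, so (19) applies. Hence
$$\langle z_+,w\rangle=\langle z_-,w\rangle=\tfrac12\langle|z|,w\rangle\asymp_P1.$$
Finally,
$$\lambda_1\ge\langle|z|,W|z|\rangle=\langle z,Wz\rangle+4\langle z_+,Wz_-\rangle\ge\lambda_2+4\langle z_+,Wz_-\rangle.$$
Lemma 11, with $\zeta$ small, bounds the last term from below in probability. ∎

## 7. Proof of Theorem 1

Put $t=t_*+\lambda n^{-1/3}$, with $\lambda$ bounded. By Proposition 9(a), $t-s\asymp1/\chi$, where still $\chi=\chi(s)$. Let $X_n(\lambda)$ be the ranked cluster sizes at time $t$, divided by $n^{2/3}$. Define $\tilde X_n(\lambda)$ in the same way, after deleting all small clusters of time $s$.

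**Step 1: small clusters are negligible.** Suppose $x\leftrightarrow y$ at time $t$, but not after the deletion. Then a simple path of time-$s$ clusters from $x$ to $y$ passes through a small cluster $D$. Given $D$, BK bounds the expected number of such pairs by $|D|^2(1+(t-s)\chi(t))^2$. By (A3), (16) and Proposition 9(d),
$$\mathbb E\|X_n(\lambda)-\tilde X_n(\lambda)\|^2\lesssim n^{-4/3}\cdot n\sqrt m\cdot\eta^{-2}\longrightarrow0 .$$

**Step 2: convergence with random constants.** Given the graph at time $s$, the big clusters are joined with rate matrix $(t-s)\chi W$. Put $\sigma=\|v\|_3$ and
$$\hat a_n=\frac{\eta^{1/2}\langle v,w\rangle}\sigma,\qquad\hat b_n=\frac{\eta\lambda_1}{\sigma^2},\qquad\hat c_n=\frac{(t_*-s)\chi\lambda_1-1}{\sigma^2}.$$
The rate matrix is then $(1+(\hat b_n\lambda+\hat c_n)\sigma^2)\,W/\lambda_1$. By Proposition 12, $\hat a_n\asymp_P1$ and $\hat b_n\asymp_P1$.

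Proposition 12 also verifies the hypotheses of Theorem 2 in probability, for $M=W/\lambda_1$ and the weights $|A|$, with $\delta=O_P(\eta^{1/4})$. After Skorokhod representation along a subsequence, they hold almost surely with a random $\gamma>0$. Thus
$$\tilde X_n(\lambda)=\hat a_nY_n(\hat b_n\lambda+\hat c_n),$$
where $Y_n\Rightarrow\xi$ conditionally on the graph at time $s$. The norm $\|Y_n(\cdot)\|$ is nondecreasing.

**Step 3: $\hat c_n$ is tight.** Let $S_k(\lambda)=\|X_n(\lambda)\|_k^k$. For fixed $\lambda\le-1$ and large $n$, Proposition 9(a) and (3) give $\mathbb ES_2\asymp1/|\lambda|$ and $\mathbb ES_4\lesssim|\lambda|^{-5}$. The constants do not depend on $\lambda$. By Lemma 4,
$$\mathbb E|S_2-\mathbb ES_2|\lesssim|\lambda|^{-5/2},\qquad\mathbb E|S_3-\mathbb ES_3|\lesssim|\lambda|^{-7/2}. \tag{20}$$

If mass of $\hat c_n$ escaped to $+\infty$, then Step 2, monotonicity and (A4) would contradict $\mathbb ES_2(0)=1/2$. Suppose instead that mass $\zeta>0$ escaped to $-\infty$. Then, for every fixed $\lambda$, $S_2(\lambda)$ would tend to zero on an event of probability $\zeta-o(1)$. For large $|\lambda|$ this contradicts (20), which gives $\mathbb P(S_2<\mathbb ES_2/2)\lesssim|\lambda|^{-3/2}$.

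**Step 4: the constants are deterministic.** Pass to a subsequence along which $(\hat a_n,\hat b_n,\hat c_n)\to(a,b,c)$ in law. We may also assume that $\mathbb ES_k(\lambda)\to h_k(\lambda)$ for $k=2,3$ and all negative integers $\lambda$. Then $X_n(\lambda)\Rightarrow X(\lambda):=a\,\xi(b\lambda+c)$, with $\xi$ independent of $(a,b,c)$.

Let $\lambda\to-\infty$ through the integers. By (20), Fatou's lemma and $h_2\asymp1/|\lambda|$,
$$\|X(\lambda)\|^{-2}-1/h_2(\lambda)\to0,\qquad|\lambda|^3\big(\|X(\lambda)\|_3^3-h_3(\lambda)\big)\to0$$
in probability. Comparing with (A4) gives
$$\frac{b\lambda+c}{a^2}+\frac1{h_2(\lambda)}\to0,\qquad|\lambda|^3h_3(\lambda)\to\frac{a^3}{b^3}.$$
A limit in probability of constants is constant. Dividing the first relation by $\lambda$ shows that $b/a^2$ is constant, and then so is $c/a^2$. The second relation shows that $a/b$ is constant. Hence $a$, $b$ and $c$ are deterministic.

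**Step 5: the full sequence.** The triple $(\hat a_n,\hat b_n,\hat c_n)$ was defined without reference to any subsequence. Every subsequence has a further subsequence of Case I or II. So it has one along which the triple converges in probability to a constant $(a,b,c)\in(0,\infty)^2\times\mathbb R$, and $X_n(\lambda)\Rightarrow a\xi(b\lambda+c)$.

The medians $(\bar a_n,\bar b_n,\bar c_n)$ therefore eventually lie in a compact subset of $(0,\infty)^2\times\mathbb R$. Along the full sequence,
$$\bar a_n^{-1}X_n\big((\lambda-\bar c_n)/\bar b_n\big)\Rightarrow\xi(\lambda).$$
Let $p_n$ correspond to the time $t_*-\bar c_nn^{-1/3}/\bar b_n$, and put
$$a_n=1/\bar a_n,\qquad b_n=\frac{1-p_n}{d\,p_n\bar b_n}.$$
Since $t_*\to t_c$ in Cases I and II, these constants are bounded away from $0$ and $\infty$, and $p_n$ has the stated limits. Substituting $t=-d\log(1-p)$ completes the proof. ∎
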